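\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HF}{\mathsf{HF}}
\newcommand{\LHF}{\mathsf{LHF}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\K}{\mathfrak{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title[A quantitative converse to Kleiner's theorem]{A quantitative converse to Kleiner's theorem\\ for all finitely generated groups}
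\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a virtually nilpotent group, the space of harmonic functions of growth degree at most $k$ has dimension bounded by a polynomial in $k$. We prove the converse: on every other finitely generated group this dimension is at least $e^{c\sqrt k}$ for all large $k$. It is infinite for large $k$ unless the group has virtually nilpotent quotients of unbounded Hirsch length. We also extend the theorem of Meyerovitch and Yadin on harmonic functions of linear growth from solvable groups to all elementary amenable groups, and from linear growth to Lipschitz functions. Their conjecture for general groups remains open.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Kleiner \cite{Kle}, adapting work of Colding and Minicozzi \cite{CM}, showed that on a group of polynomial growth the harmonic functions of growth degree at most $k$ form a finite dimensional space $\HF_k$. From this he deduced Gromov's theorem \cite{Gro} that such groups are virtually nilpotent. The dimension of $\HF_k$ on these groups is in fact bounded by a polynomial in $k$ \cite{HJ,MPTY,PS}. Meyerovitch and Yadin proposed that finite dimensionality occurs for no other group.

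\begin{conj}[\cite{MY}]\label{conj}
For a finitely generated group $G$ and a symmetric, finitely supported, generating probability measure $\mu$, these conditions are equivalent:
\begin{enumerate}
\item $G$ is virtually nilpotent;
\item $G$ has polynomial growth;
\item $\HF_k(G,\mu)$ is finite dimensional for every $k$;
\item $\HF_k(G,\mu)$ is finite dimensional for some $k\ge1$.
\end{enumerate}
\end{conj}

They proved the conjecture for virtually solvable groups and for linear groups. Perl and Yadin \cite{PY} proved an analogue for connected groups. Meyerovitch, Perl, Tointon and Yadin \cite{MPTY} showed that a finite dimensional $\HF_k$ consists of polynomials on a finite index subgroup. Tointon \cite{Toi} showed that the space of \emph{all} harmonic functions is finite dimensional only for virtually cyclic groups. The corresponding question for Lipschitz harmonic functions is raised in \cite{BDKY} and, already for solvable groups, in \cite[Section 2.3]{MY}.

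Our main result is a converse to the polynomial dimension bound that assumes nothing about the group. As far as we know, no such converse was available. We also prove Conjecture \ref{conj}, in its Lipschitz form, for elementary amenable groups. We do not prove the whole conjecture, and Section \ref{sec:open} describes what is missing.

\subsection{Notation}
The group $G$ has a finite symmetric generating set $S$ and word length $|x|$. The edges of its Cayley graph join $x$ to $xs$ for $s\in S$. As in \cite{MY}, a probability measure $\mu$ on $G$ is \textbf{courteous} if it is symmetric, its support generates $G$, and $\sum_x\mu(x)e^{\eps|x|}<\infty$ for some $\eps>0$. All measures denoted by $\mu$ are courteous.

Put $Pf(x)=\sum_s\mu(s)f(xs)$. A function $f:G\to\C$ is \textbf{harmonic} if $Pf=f$. The space $\HF_k=\HF_k(G,\mu)$ consists of the harmonic functions with $|f(x)|\le C(1+|x|)^k$ for some $C$. The space $\LHF\subset\HF_1$ consists of the harmonic functions that are Lipschitz on the Cayley graph. Left translations preserve these spaces. We call $f$ \textbf{$N$-invariant} if $f(nx)=f(x)$ for all $n\in N$ and $x\in G$. If some $\HF_k$ is finite dimensional then $G$ is amenable \cite[Proposition 1.3]{MY}.

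The lower central series is $G=\gamma_1(G)\ge\gamma_2(G)\ge\cdots$. We write $h(G)$ for the supremum of the Hirsch lengths of the virtually nilpotent quotients of $G$. The \textbf{half-space} of a nonzero homomorphism $\chi:G\to\R$ is the subgraph of the Cayley graph spanned by $\{\chi\ge0\}$. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Statement of main results}
Let $\mathsf p(k)$ be the number of partitions of $k$, so that $\log\mathsf p(k)\sim\pi\sqrt{2k/3}$.

\begin{thm}\label{thm:main}
Let $G$ be any finitely generated group and $\mu$ a courteous measure. If $G$ is not virtually nilpotent, then
\[
\mathsf p(k)\le\dim\HF_k(G,\mu)\le\infty\qquad\text{for all large }k .
\]
\end{thm}

Together with the known upper bound, this shows that $G$ is virtually nilpotent if and only if $\dim\HF_k$ is bounded by a polynomial in $k$. Theorem \ref{thm:main} follows from the next result, which gives the implication $(3)\Rightarrow(1)$ of Conjecture \ref{conj} whenever $h(G)<\infty$.

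\begin{thm}\label{thm:bounded}
For every $h\ge0$ there is an integer $k(h)$ with the following property. If $G$ is finitely generated, $h(G)\le h$, and $\dim\HF_{k(h)}(G,\mu)<\infty$ for some courteous $\mu$, then $G$ is virtually nilpotent.
\end{thm}

This applies, for instance, to every finitely generated extension of a torsion group or an infinite simple group by a nilpotent group. In degree one we prove the following.

\begin{thm}\label{thm:lip}
Let $G$ be finitely generated, let $\mu$ be courteous, and suppose that $\dim\LHF(G,\mu)<\infty$. Then:
\begin{enumerate}
\item every normal subgroup of $G$ with virtually nilpotent quotient is finitely generated;
\item every elementary amenable quotient of $G$ is virtually nilpotent.
\end{enumerate}
In particular, Conjecture \ref{conj} holds for all elementary amenable groups.
\end{thm}

Since $\LHF\subset\HF_k$ for $k\ge1$, this contains the main theorem of \cite{MY}. It rests on two constructions.

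\begin{thm}\label{thm:constr}
Let $G$ be finitely generated and $\mu$ courteous. Then $\dim\LHF(G,\mu)=\infty$ in each of the following cases.
\begin{enumerate}
\item $G$ is a non-abelian group of affine maps $y\mapsto\lambda(g)y+c(g)$ of a local field, and $|\lambda(g)|\ne1$ for some $g\in G$.
\item The half-space of some nonzero homomorphism $G\to\R$ is disconnected.
\end{enumerate}
\end{thm}

In case (1), functions of linear growth were constructed in \cite{MY} by random walk estimates; see also Bougerol and \'Elie \cite{BE}. We use additive characters instead, which makes the Lipschitz bound immediate. In case (2) we use the real tree that Brown \cite{Bro} associated with the Bieri--Neumann--Strebel invariant.

The proof of Theorem \ref{thm:bounded} is indirect. Let $N$ be the kernel of a largest nilpotent quotient. If $\HF_k$ is finite dimensional, then all its elements are $N$-invariant. In Section \ref{sec:reg} we turn this qualitative fact into a quantitative one: the random walk becomes $N$-invariant, in operator norm, at a high polynomial rate. In Section \ref{sec:avg} this rate lets us average along a central series of $G/N$. We obtain almost invariant vectors of polynomial size, and hence polynomial growth. Section \ref{sec:red} contains the reductions and Section \ref{sec:constr} proves Theorem \ref{thm:constr}.

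\section{Further research directions and open questions}\label{sec:open}

\subsection{Unbounded nilpotent quotients}
By Theorems \ref{thm:bounded} and \ref{thm:lip}, a counterexample to $(3)\Rightarrow(1)$ would be amenable but not elementary amenable. It would have virtually nilpotent quotients of unbounded Hirsch length, all with finitely generated kernels. Our estimates use induction on the Hirsch length and do not exclude such a group.

\begin{ques}
Does $h(G)=\infty$ imply that some $\HF_k(G,\mu)$ is infinite dimensional?
\end{ques}

A positive answer would complete the proof of $(3)\Rightarrow(1)$.

\subsection{Lowering the degree}
The integer $k(h)$ produced by our proof is very large. Conjecture \ref{conj} predicts that $k(h)=1$ works. By Theorem \ref{thm:lip}, a counterexample to this would be an extension of a finitely generated infinite group by a virtually nilpotent group.

\begin{ques}
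Can $k(h)$ be chosen independent of $h$?
\end{ques}

\section{Reductions}\label{sec:red}

\subsection{Quotients and finite index subgroups}

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item Passing to a quotient, with the image measure, does not increase $\dim\HF_k$ or $\dim\LHF$.
\item If $H\le G$ has finite index, then the hitting measure $\mu_H$ is courteous and restriction is a bijection $\HF_k(G,\mu)\to\HF_k(H,\mu_H)$. Moreover $\dim\LHF(H,\mu_H)\le\dim\LHF(G,\mu)$.
\item Without changing $\HF_k$ or $\LHF$, we may assume that $\mu$ has full support and that its spectrum on $\ell^2(G)$ lies in $[\frac13,1]$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), pull functions back. The first sentence of (2) is \cite[Lemma 3.2 and Proposition 3.4]{MY}. The extension of $\tilde f$ given there is $f(x)=\mathbb E_x\tilde f(X_\tau)$, where $\tau$ is the hitting time of $H$ by the random walk. Let $\tilde f$ be Lipschitz and let $x_i$ run over representatives of the right cosets of $H$. For $y\in H$ we have $|f(yx_i)-\tilde f(y)|\le C\,\mathbb E_{x_i}|X_\tau|<\infty$, so $f$ is Lipschitz.

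For (3), replace $\mu$ by the courteous measure $\mu'=\sum_{n\ge0}2^{-n-1}\mu^{*n}=(2-\mu)^{-1}$. Since $1-\mu'=(1-\mu)\mu'$ and $1-\mu=(2-\mu)(1-\mu')$, the two measures have the same harmonic functions of polynomial growth.
\end{proof}

\subsection{Elementary amenable groups}\label{sec:EA}
Here we deduce Theorem \ref{thm:lip} from Theorem \ref{thm:constr}. We use three known results.

\begin{itemize}
\item Let a finitely generated virtually solvable group fail to be virtually nilpotent. By passing to quotients and finite index subgroups one reaches a group as in Theorem \ref{thm:constr}(1). This is \cite[Proposition 3.5 and Lemmas 5.1, 5.2]{MY}, based on \cite{Grv,Bre}.
\item Let $M$ be finitely generated and $[M,M]\le N\le M$. Then $N$ is finitely generated if and only if every nonzero $\chi:M\to\R$ vanishing on $N$ has a connected half-space. This is the theorem of Bieri, Neumann and Strebel \cite{BNS}, in the form given in \cite{Str}.
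\item Let a finitely generated elementary amenable group fail to be virtually nilpotent. Then it has a virtually polycyclic quotient which either is not virtually nilpotent or has a kernel that is not finitely generated. This is due to Osin \cite[Proposition 3.1]{Osi}, and it is used in a similar way in \cite{Toi}.
\end{itemize}

Given a nonzero $\chi:G\to\R$, rescale it so that $\max_S\chi=\chi(s_0)=1$ with $s_0\in S$. For $r\le\chi(x)$, let $\Omega_r(x)$ be the component of $x$ in the subgraph spanned by $\{\chi\ge r\}$. Then
\begin{equation}\label{eq:comp}
g\,\Omega_r(x)=\Omega_{r+\chi(g)}(gx),\qquad xy\in\Omega_{\chi(x)-|y|}(x).
\end{equation}

\begin{lem}\label{lem:lcs}
If $G$ and $\gamma_2(G)$ are finitely generated, then so is every $\gamma_i(G)$.
\end{lem}

\begin{proof}
Let $i\ge2$, and suppose that $M=\gamma_i(G)$ is finitely generated but $\gamma_{i+1}(G)$ is not. Then some nonzero $\chi:M\to\R$ vanishes on $\gamma_{i+1}(G)$ and has a disconnected half-space. We use the notation above in the Cayley graph of $M$. Set
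\begin{gather*}
\nu(x,y)=\sup\{r:\Omega_r(x)=\Omega_r(y)\}\qquad(x,y\in M),\\
\ell(g)=\sup_{x,y\in M}\big|\nu(gxg^{-1},gyg^{-1})-\nu(x,y)\big|\qquad(g\in G).
\end{gather*}
Conjugation by $g^{\pm1}$ preserves $\chi$ and sends edges to paths of bounded length, so $\ell(g)<\infty$. Clearly $\ell$ is symmetric and subadditive.

We claim that $\ell(z)\ge|\chi(z)|$ for $z\in M$. Choose $y_0\notin\Omega_0(1)$ with $\chi(y_0)\ge0$, and put $x=s_0^n$ and $y=y_0s_0^n$ with $n>|z|$. Then $\nu(x,y)\le0$. By \eqref{eq:comp}, both $\nu(x,xz^{-1})$ and $\nu(y,yz^{-1})$ are positive. Hence $\nu(xz^{-1},yz^{-1})=\nu(x,y)$, and so $\nu(zxz^{-1},zyz^{-1})=\nu(x,y)+\chi(z)$. This proves the claim.

Now let $a\in G$ and $b\in\gamma_{i-1}(G)$. Modulo $\gamma_{i+1}(G)$ we have $[a^m,b^m]=[a,b]^{m^2}$. Therefore
\[
m^2|\chi([a,b])|\le\ell([a^m,b^m])\le2m(\ell(a)+\ell(b))
\]
for all $m\ge1$. Thus $\chi$ vanishes on the commutators $[a,b]$. These generate $M$, which is a contradiction.
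\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lip} assuming Theorem \ref{thm:constr}]
Let $G/N$ be virtually nilpotent. There are a finite index subgroup $H\ge N$ and an index $i$ with $\gamma_i(H)\le N$. By Lemma \ref{lem:basic} and Theorem \ref{thm:constr}(2), all half-spaces of $H$ are connected, so $\gamma_2(H)$ is finitely generated. By Lemma \ref{lem:lcs}, so is $\gamma_i(H)$. The group $N/\gamma_i(H)$ is a subgroup of a finitely generated nilpotent group, and (1) follows.

By Lemma \ref{lem:basic} and Theorem \ref{thm:constr}(1), every virtually solvable quotient of $G$ is virtually nilpotent. This and (1) hold also for each quotient of $G$, so Osin's result gives (2).
\end{proof}

\subsection{The reduction for general groups}
Sections \ref{sec:reg} and \ref{sec:avg} prove the following statement.

\begin{thm}\label{thm:key}
For every $h\ge0$ there is $k\ge1$ with the following property. Let $G$ be a finitely generated amenable group with a courteous measure $\mu$. Let $N$ be a normal subgroup such that $N/[N,N]$ is finite and $G/N$ is torsion-free nilpotent of Hirsch length $h$. If every function in $\HF_k(G,\mu)$ is $N$-invariant, then $G$ has polynomial growth.
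\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:bounded} assuming Theorems \ref{thm:lip} and \ref{thm:key}]
Let $k=k(h)$ be the largest of the integers given by Theorem \ref{thm:key} for Hirsch lengths $0,\dots,h$. Assume that $\dim\HF_k<\infty$ and that $\mu$ has full support. Then $G$ is amenable.

Choose $N\lhd G$ with $G/N$ virtually nilpotent of the maximal Hirsch length $h(G)$. Let $N_1\le N$ be normal in $G$ with $G/N_1$ virtually solvable. By Theorem \ref{thm:lip}, $G/N_1$ is virtually nilpotent, so $N/N_1$ is finite by maximality. In particular $N/[N,N]$ is finite.

As in \cite{MPTY}, consider the kernel $L$ of the action of $G$ on $\HF_k$. The group $G/L$ is linear, finitely generated and amenable, so it is virtually solvable \cite{Tits}. Hence $F=N/(N\cap L)$ is finite.

Let $f\in\HF_k$, viewed as a function on $G/(N\cap L)$. Let $g$ be $f$ minus its average over cosets of $F$. Since $F$ is normal, $g$ is harmonic. Write the image of $\mu$ as $c\,\mathrm{unif}_F+(1-c)\nu$, where $0<c<1$ and $\nu$ is a probability measure. Then $g(x)=(1-c)\sum_s\nu(s)g(xs)$. Iterating gives $|g(x)|\le C(1-c)^n(1+|x|+n)^k$ for all $n$, so $g=0$. Thus every $f\in\HF_k$ is $N$-invariant.

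Take a finite index subgroup $H\ge N$ with $H/N$ torsion-free nilpotent. By Lemma \ref{lem:basic}(2), Theorem \ref{thm:key} applies to $(H,\mu_H)$. So $H$ has polynomial growth, and $G$ is virtually nilpotent by Gromov's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:bounded}]
The spaces $\HF_k$ increase with $k$, so we may assume that all are finite dimensional. Then $h(G)=\infty$ by Theorem \ref{thm:bounded}. Thus finite index subgroups of $G$ have torsion-free nilpotent quotients $Q$ of arbitrarily large Hirsch length. By Lemma \ref{lem:basic}, $\dim\HF_k(Q)\le\dim\HF_k(G)$ for the induced measure on $Q$.

Let $d_i$ be the rank of $\gamma_i(Q)/\gamma_{i+1}(Q)$. Homomorphisms to $\R$ are harmonic, so $d_1\le\dim\HF_1(G)$. Since $d_i\le d_1^i$, the nilpotency classes of the groups $Q$ are unbounded. Given $k$, choose $Q$ of class at least $k$. As $Q$ is torsion-free, $d_1,\dots,d_k\ge1$.

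We use the following facts from \cite{MPTY} about the space $\mathcal P^k$ of polynomials of degree at most $k$ on $Q$. Its elements have growth degree at most $k$, and $1-P$ maps it into $\mathcal P^{k-2}$. Its dimension is the number of monomials of weight at most $k$ in a set of variables containing $d_i$ variables of weight $i$. Hence $\dim\HF_k(Q)\ge\dim\mathcal P^k-\dim\mathcal P^{k-2}$. This is at least the number of monomials of weight exactly $k$, which is at least $\mathsf p(k)$.
\end{proof}

\section{Two constructions of Lipschitz harmonic functions}\label{sec:constr}

In this section we prove Theorem \ref{thm:constr}. We assume that $\mu$ has full support. In both cases we write down a function that is almost harmonic and correct it by a bounded function.

\subsection{Affine groups}

\begin{proof}[Proof of Theorem \ref{thm:constr}(1)]
Let $\FF$ be the local field and $\psi$ a nontrivial continuous additive character of $\FF$. For $0<\delta\le1$ we have $|\psi(y)-1|\le C|y|^\delta$. Put $\chi=\log|\lambda|$. Note that $c(xs)=c(x)+\lambda(x)c(s)$, that $|\chi(s)|\le C|s|$, and that $|c(s)|\le e^{C|s|}$.

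The subgroup $\Lambda=\ker\lambda$ is nontrivial. The set of $\xi\in\FF$ with $\psi(\xi c(\Lambda))=\{1\}$ is therefore proper. It is closed and invariant under $\lambda(G)$. Choose $\xi_0$ outside it and put $Y=\xi_0\overline{\lambda(G)}$, the closure being taken in $\FF^\times$. Then $\psi(\xi c(\cdot))$ is a nontrivial character of $\Lambda$ for every $\xi\in Y$. So the continuous function
\[
\kappa(\xi)=\mu(\Lambda)-\Big|\sum_{s\in\Lambda}\mu(s)\psi(\xi c(s))\Big|
\]
is positive on $Y$. For functions $\varphi$ on $Y$ define
\[
W\varphi(\xi)=\sum_s\mu(s)\psi(\xi c(s))\varphi(\xi\lambda(s)),\qquad
W_0\varphi(\xi)=\sum_s\mu(s)\varphi(\xi\lambda(s)).
\]
The operator $W_1=W_0-\kappa$ preserves positivity, and $|W\varphi|\le W_1|\varphi|$.

Write $r=\log|\xi|$, $\varphi_0=\max(-r,0)$ and $\omega=e^{-\eps|r|}$. We claim that $|W\varphi_0-\varphi_0|\le C\omega$ if $\eps>0$ is small enough. Since $\chi(s)$ is centered with exponential tails, $|W_0\varphi_0-\varphi_0|\le C\omega$. For $r\ge0$ this suffices, because $\varphi_0$ vanishes there and $|W\varphi_0|\le W_0\varphi_0$. For $r<0$ we add the bound
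\[
|W\varphi_0-W_0\varphi_0|\le C\sum_s\mu(s)|\xi c(s)|^{2\eps}(|r|+|\chi(s)|)\le C\omega .
\]

By the symmetry of $\mu$,
\[
W_0\omega\ge\omega\sum_{|\chi(s)|\le|r|}\mu(s)\cosh(\eps\chi(s)).
\]
So there are $R$ and $0<\eta<1$ with $W_0\omega\ge(1+\eta)\omega$ for $|r|>R$. On the compact set $\{|r|\le R\}\subset Y$ the function $\kappa$ is bounded away from zero. Hence, for a large constant $b$, the bounded positive function $V=b-\omega$ satisfies
\[
V-W_1V=W_0\omega-\omega+\kappa V\ge\eta\omega\qquad\text{on }Y .
\]
It follows that $\sum_{t\ge0}W_1^t\omega\le V/\eta$. Therefore
\[
\varphi=\varphi_0+\sum_{t\ge0}W^t(W\varphi_0-\varphi_0)
\]
is well defined, $\varphi-\varphi_0$ is bounded, and $W\varphi=\varphi$.

For $\xi\in Y$ put $f_\xi(x)=\psi(\xi c(x))\varphi(\xi\lambda(x))$. This function is harmonic because $W\varphi=\varphi$. It is unbounded, hence nonzero. For $s\in S$ and $\xi'=\xi\lambda(x)$,
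\[
|f_\xi(xs)-f_\xi(x)|\le C\min(1,|\xi'|)\,(1+\varphi_0(\xi'))+C ,
\]
so $f_\xi$ is Lipschitz. Finally, $f_\xi(zx)=\psi(\xi c(z))f_\xi(x)$ for $z\in\Lambda$. These characters of $\Lambda$ are nontrivial and tend pointwise to $1$ as $\xi\to0$ in $Y$. So infinitely many of them are distinct, and the corresponding $f_\xi$ are linearly independent.
\end{proof}

\subsection{Disconnected half-spaces}
Let $\chi$ have a disconnected half-space. We keep the notation of Section \ref{sec:EA} and write $\Omega_r=\Omega_r(1)$ for $r\le0$. By \eqref{eq:comp},
\[
g\Omega_0\subset\Omega_0\quad(g\in\Omega_0),\qquad s_0^n\Omega_{-R}\subset\Omega_0\quad(n\ge R\ge0).
\]
Choose $g\notin\Omega_0$ with $\chi(g)\ge0$, and put $a=s_0^{|g|}$ and $b=ag$. Then $a,b\in\Omega_0$. Since $g\Omega_0\subset\Omega_0(g)$, the sets $a\Omega_0$ and $b\Omega_0$ are disjoint.

Let $T$ be the set of pairs $(r,\Omega)$, where $\Omega$ is a component of $\{\chi\ge r\}$. Labelling each component by its first element in an enumeration of $G$ identifies $T$ with a Borel subset of $\R\times G$. Give it the product of Lebesgue and counting measure. The action $g(r,\Omega)=(r+\chi(g),g\Omega)$ preserves this measure and defines an orthogonal representation $\pi$ on the real space $L^2(T)$. Put
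\[
T_R=\{(r,\Omega):r\ge-R,\ \Omega\subset\Omega_{-R}\},\qquad
\En(\phi)=\tfrac12\sum_g\mu(g)\|\pi(g)\phi-\phi\|^2 .
\]

\begin{lem}\label{lem:green}
If $\theta,\theta'\in L^2(T)$ are nonnegative and supported in $T_R$, then
\[
\sum_{t\ge0}\ip{\pi(\mu)^t\theta,\theta'}\le C(1+R)^2\|\theta\|\,\|\theta'\| .
\]
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq:hardy}
|\ip{\phi,\theta}|\le C(1+R)\|\theta\|\,\En(\phi)^{1/2}\qquad\text{for all }\phi\in L^2(T).
\end{equation}
Let $R=0$ and $A=\frac12(\pi(a)+\pi(b))$. The $2^n$ images of $T_0$ under words of length $n$ in $a,b$ are disjoint, so $\|A^n\theta\|=2^{-n/2}\|\theta\|$. Thus $\theta=\sum_{n\ge0}(1-A)A^n\theta$. Since $\|(1-A^*)\phi\|\le C\En(\phi)^{1/2}$, we get \eqref{eq:hardy}.

For general $R$ let $n=\lceil R\rceil$. Then $\theta_1=\pi(s_0^n)\theta$ is supported in $T_0$, and $\ip{\phi,\theta}=\ip{\phi,\theta_1}+\ip{\pi(s_0^n)\phi-\phi,\theta_1}$. The last term is at most $Cn\,\En(\phi)^{1/2}\|\theta\|$ in absolute value. This proves \eqref{eq:hardy}.

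Now let $\frac12<\beta<1$ and $\phi=\sum_t\beta^t\pi(\mu)^t\theta$. Then $\beta\En(\phi)\le\ip{(1-\beta\pi(\mu))\phi,\phi}=\ip{\theta,\phi}$. So \eqref{eq:hardy} gives $\En(\phi)^{1/2}\le C(1+R)\|\theta\|$. Apply \eqref{eq:hardy} to $\ip{\phi,\theta'}$ and let $\beta\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:constr}(2)]
For $-1\le r\le0$ put $u_r=(\chi-r)\one_{\Omega_r}$, and let $u=\int_{-1}^0u_r\,dr$. Define subsets of $T$ by
\[
\rho_x=\{(r,\Omega_r(x)):r\le\chi(x)\},\qquad E_s=\rho_1\triangle\rho_s,\qquad Z=\{(r,\Omega_r):-1\le r\le0\}.
\]
By \eqref{eq:comp}, $E_s$ lies in $T_{|s|}$ and has measure at most $3|s|$.

The quantity $u_r(xs)-u_r(x)-\chi(s)\one_{\Omega_r}(x)$ vanishes unless exactly one of $x,xs$ lies in $\Omega_r$, that is, unless $(r,\Omega_r)\in xE_s$. In that case both $\chi(x)$ and $\chi(xs)$ are less than $r+|s|$, so the quantity is at most $2|s|$ in absolute value. Hence $u$ is Lipschitz. Since $\sum_s\mu(s)\chi(s)=0$, we also get
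\[
|Pu-u|\le2\sum_s\mu(s)|s|\,\phi_s,\qquad\text{where }\phi_s(x)=\ip{\pi(x)\one_{E_s},\one_Z}.
\]

Suppose that $\phi_s(x)>0$. Then $x^{-1}Z$ meets $T_{|s|}$. It consists of nested components whose levels fill an interval of length one, so $x^{-1}Z\subset T_{|s|+1}$. By Lemma \ref{lem:green},
\[
\sum_{t\ge0}P^t\phi_s(x)=\sum_{t\ge0}\ip{\pi(\mu)^t\one_{E_s},\one_{x^{-1}Z}}\le C(1+|s|)^3 .
\]
The strong Markov property at the first visit to $\{\phi_s>0\}$ extends this bound to all $x\in G$. Thus $w=\sum_{t\ge0}P^t(Pu-u)$ converges absolutely and is bounded, and $f=u+w$ is harmonic and Lipschitz.

The function $u$ is supported in $\Omega_{-1}$, and $u(s_0^n)\to\infty$. The sets $a^ibs_0\Omega_{-1}\subset a^ib\Omega_0$, for $i\ge0$, are pairwise disjoint. So the translates of $u$ by the elements $a^ibs_0$ are linearly independent modulo bounded functions. The same translates of $f$ are therefore linearly independent.
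\end{proof}

\section{From invariance of harmonic functions to fast mixing}\label{sec:reg}

In this section and the next, $G,\mu,N,h$ are as in Theorem \ref{thm:key}, and $\mu$ is normalized as in Lemma \ref{lem:basic}(3). Constants may depend on all these data. It will be important that the \emph{exponents} depend only on $h$ and on other exponents.

Fix normal subgroups $N=M_0<M_1<\dots<M_h=G$ such that $M_l/M_{l-1}$ is infinite cyclic and central in $G/M_{l-1}$. Let $z_l\in M_l$ map to a generator, and put $\zeta_l=z_l-1$.

Let $\A$ be the convolution algebra of real sums $a=\sum_xa(x)x$ with $\sum_x|a(x)|(1+|x|)^q<\infty$ for all $q$. It has the involution $x^*=x^{-1}$ and acts on the real space $\ell^2(G)$ by left convolution. From now on $[a,b]=ab-ba$, and $\|\cdot\|$ is the $\ell^2$ norm or the operator norm. Put $\Delta=1-\mu\in\A$ and
\[
\En(v)=\ip{\Delta v,v}=\tfrac12\sum_g\mu(g)\|(g-1)v\|^2,\qquad\text{so that}\quad\|(g-1)v\|\le C|g|\,\En(v)^{1/2}.
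\]
Let $\J_l$ be the kernel of the map from $\A$ onto the corresponding algebra of $G/M_l$. It is a self-adjoint two-sided ideal, and for $l\ge1$
\begin{equation}\label{eq:ideals}
\J_l=\J_{l-1}+\A\zeta_l,\qquad[a,z_l^{\pm1}]\in\J_{l-1}\quad(a\in\A).
\end{equation}
The second statement holds because $z_l$ is central modulo $M_{l-1}$. For the first, let $\sigma(x)$ be a shortest element of $xM_l$, depending only on the coset. Modulo $\J_{l-1}$, an element $a\in\J_l$ equals $\sum_xa(x)\sigma(x)(z_l^{m(x)}-1)$. Here $|m(x)|$ is polynomially bounded in $|x|$, since cyclic subgroups of finitely generated nilpotent groups are at most polynomially distorted. So this sum lies in $\A\zeta_l$.

We use the seminorms
\[
D_j(v)=\max_{s_1,\dots,s_j\in S}\|(s_1-1)\cdots(s_j-1)v\|,\qquad R_q(v)=\sup_{1\ne n\in N}\frac{\|(n-1)v\|}{|n|^q},
\]
with $D_0(v)=\|v\|$. Let $I$ and $I_N$ be the augmentation ideals of $\R G$ and $\R N$. The products in the definition of $D_j$ generate $I^j$ as a left ideal of $\R G$, and $\J_h^j$ as a left ideal of $\A$. Since $I_N/I_N^2\cong(N/[N,N])\otimes\R=0$, we have
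\begin{equation}\label{eq:perfect}
I_N=I_N^2,\qquad\text{and hence}\quad I_N\subset I^j\text{ for all }j.
\end{equation}

\subsection{Preliminary lemmas}

\begin{lem}\label{lem:taylor}
For each $j\ge1$ there is a linear projection $\tau$ of $\R G$ onto $I^j$ such that $\|\tau(x)v\|\le C(1+|x|)^jD_j(v)$ for all $x\in G$ and $v\in\ell^2(G)$. Consequently $R_j(v)\le CD_j(v)$.
\end{lem}

\begin{proof}
Write $x=s_1\cdots s_m$ with $m=|x|$. Iterating the identity $x=1+\sum_is_1\cdots s_{i-1}(s_i-1)$ gives
\[
x=\sum_{r<j}\ \sum_{i_1<\dots<i_r}(s_{i_1}-1)\cdots(s_{i_r}-1)+\sum_{i_1<\dots<i_j}s_1\cdots s_{i_1-1}(s_{i_1}-1)\cdots(s_{i_j}-1).
\]
There are at most $C(1+m)^j$ terms. Let $\tau$ be any projection onto $I^j$. It fixes the terms of the second sum. The terms of the first sum belong to a fixed finite set, which $\tau$ maps into $I^j$. So every term $y$ satisfies $\|\tau(y)v\|\le CD_j(v)$. The last assertion follows because $n-1=\tau(n)-\tau(1)$ for $n\in N$, by \eqref{eq:perfect}.
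\end{proof}

\begin{lem}\label{lem:errors}
Fix $q$, $a\in\A$ and $e\in\J_0$. There is $C$ such that for all $v$,
\[
R_q(av)\le CR_q(v),\qquad\|ev\|\le CR_q(v),\qquad|\ip{ev,v}|\le CR_q(v)^2 .
\]
\end{lem}

\begin{proof}
Since $\|(n-1)xv\|=\|(x^{-1}nx-1)v\|$, we have $R_q(xv)\le(1+2|x|)^qR_q(v)$. This gives the first bound. Using shortest coset representatives, write $e=\sum_xe(x)\sigma(x)(n_x-1)$ with $|\sigma(x)|\le|x|$, $n_x\in N$ and $|n_x|\le2|x|$. This gives the second.

The nilpotent group $G/N$ is finitely presented with a polynomial Dehn function (see \cite{GHR}). So each $n\in N$ is a product of at most $C|n|^C$ conjugates of elements from a fixed finite subset of $N$, by conjugators of length at most $C|n|^C$. Apply \eqref{eq:perfect} to each element of this finite set. Then $\sigma(x)(n_x-1)$ becomes a combination, with bounded coefficients, of polynomially many terms $y(n_1-1)(n_2-1)y'$. Here $n_1,n_2$ lie in a fixed finite subset of $N$, and $|y|,|y'|$ are polynomially bounded in $|x|$. Finally,
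\[
|\ip{(n_2-1)y'v,(n_1^{-1}-1)y^{-1}v}|\le C(1+|y|)^q(1+|y'|)^qR_q(v)^2 .
\]
Summing over $x$ gives the third bound.
\end{proof}

\subsection{An a priori estimate}
The next proposition is a crude discrete relative of the subelliptic estimates for sums of squares of vector fields (compare \cite{Koh}). It makes no assumption on harmonic functions. Its point is that the failure of $G$ to be nilpotent costs only the term $R_q(v)$, with $q$ arbitrarily large.

\begin{prop}\label{prop:apriori}
For every $i\ge0$ there is $j=j(i,h)>i$ such that, for every $q$, there is $C$ with
\[
D_j(v)\le C\big(D_i(\Delta v)+R_q(v)\big)\qquad\text{for all }v\in\ell^2(G).
\]
\end{prop}

\begin{proof}
Fix $q$ and a sequence of positive numbers $\delta_t$. Call a sequence of vectors $v=(v_t)$ \emph{admissible} if $R_q(v_t)=O(\delta_t)$. Say that $u\in\A$ \emph{kills} $v$ if $\|uv_t\|=O(\delta_t)$. By Lemma \ref{lem:errors}, if $v$ is admissible then so is $av$ for $a\in\A$, and the elements that kill $v$ form a left ideal containing $\J_0$. So we may compute in $\B=\A/\J_0$. Let $J_l$ be the image of $\J_l$ in $\B$, and put $J=J_h$. We prove the following statement by downward induction on $l$.

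\smallskip
\noindent$(*_l)$\quad\emph{For every $i$ there is $j>i$, depending only on $i,l,h$, such that if $J^i\Delta$ and $J^iJ_l$ kill an admissible sequence, then so does $J^j$.}
\smallskip

Since $J_0=0$ and the sequences are arbitrary, $(*_0)$ implies the proposition. For $l=h$ take $j=i+1$. Assume $(*_{l+1})$. Write $\zeta=\zeta_{l+1}$ and $\K=J_{l+1}$, and let $v$ be admissible and killed by the left ideal $\mathfrak L=J^i\Delta+J^iJ_l$.

\smallskip
\noindent\textbf{Step I: An Artin--Rees type inclusion.}
For $1\le r\le l$ we have $\zeta_r\zeta\in\zeta\zeta_r+J_{r-1}$. By \eqref{eq:ideals} this gives $J_r\zeta\subset\K J_r+J_{r-1}$. Induction on $r$ yields $J_r\zeta^r\subset\K J_r$, and in particular $J_l\zeta^h\subset\K J_l$. Hence
\begin{equation}\label{eq:AR}
\K^aJ_l\zeta^b\subset\K^rJ_l\qquad\text{whenever }a+b\ge hr .
\end{equation}
Let $m=h(i+1)+1$. Expanding $\K=J_l+\B\zeta$ repeatedly from the right, we get
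\begin{equation}\label{eq:power}
\K^{m+1}\subset\B\zeta^{m+1}+\sum_{a+b=m}\K^aJ_l\zeta^b\subset\B\zeta^{m+1}+\mathfrak L .
\end{equation}

\smallskip
\noindent\textbf{Step II: $\zeta^{m+1}$ kills $v$.}
We have
\[
\Delta\zeta^m=\zeta\cdot\zeta^{m-1}\Delta+\sum_{a+b=m-1}\zeta^a[\Delta,\zeta]\zeta^b .
\]
The first term lies in $\K J^i\Delta$. The sum lies in $\K^{i+1}J_l$ by \eqref{eq:ideals} and \eqref{eq:AR}. Thus $(\zeta^*)^m\Delta\zeta^m\in\K^{m+1}\mathfrak L$.

The ideal $\K^{m+1}$ is self-adjoint. So in $\A$ we can write $(\zeta^*)^m\Delta\zeta^m=e+\sum_\alpha x_\alpha^*y_\alpha$ with a finite sum, where $e\in\J_0$, each $x_\alpha$ maps into $\K^{m+1}$, and each $y_\alpha$ maps into $\mathfrak L$. Then $\|y_\alpha v_t\|=O(\delta_t)$. By \eqref{eq:power}, $\|x_\alpha v_t\|=O(\delta_t+\|\zeta^{m+1}v_t\|)$. By Lemma \ref{lem:errors}, $\ip{ev_t,v_t}=O(\delta_t^2)$. Therefore
\[
\|\zeta^{m+1}v_t\|^2\le C\,\En(\zeta^mv_t)=O\big(\delta_t^2+\delta_t\|\zeta^{m+1}v_t\|\big),
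\]
and so $\|\zeta^{m+1}v_t\|=O(\delta_t)$.

\smallskip
\noindent\textbf{Step III: Removing the powers of $\zeta$.}
Suppose that $J^r\zeta^{a+1}$ kills $v$, where $r\ge i$ and $a\ge0$. By \eqref{eq:ideals},
\[
J^r\Delta\zeta^a\subset J^r\Delta+J^rJ_l,\qquad J^r\K\zeta^a\subset J^rJ_l+J^r\zeta^{a+1}.
\]
So $J^r\Delta$ and $J^r\K$ kill the admissible sequence $\zeta^av$. By $(*_{l+1})$, $J^{r'}\zeta^a$ kills $v$ for some $r'>r$ depending only on $r,l,h$. Start from $a=m$ and $r=i$, as Step II allows, and descend to $a=0$. This proves $(*_l)$.
\end{proof}

\subsection{Removing the error term}
We now use the hypothesis on harmonic functions. Deriving an estimate from a Liouville theorem by compactness is a familiar device in elliptic theory; see \cite{AL,Sim}.

\begin{prop}\label{prop:closed}
Let $j=j(i,h)$. If every function in $\HF_j$ is $N$-invariant, then $D_j(v)\le CD_i(\Delta v)$ for all $v\in\ell^2(G)$.
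\end{prop}

\begin{proof}
Otherwise there are vectors with $D_j(v_t)=1$ and $D_i(\Delta v_t)\to0$. By Proposition \ref{prop:apriori}, $\liminf R_{j+1}(v_t)>0$. By Lemma \ref{lem:taylor}, $|n|^{-j-1}\|(n-1)v_t\|\le C/|n|$ for $1\ne n\in N$. So, along a subsequence, there is a fixed $n\in N$ with $\|(n-1)v_t\|\ge c$.

Let $w_t$ be the unit vector in the direction of $(n-1)v_t$. With $\tau$ as in Lemma \ref{lem:taylor}, put $g_t(x)=\ip{\tau(x)v_t,w_t}$. Then $|g_t(x)|\le C(1+|x|)^j$, so along a further subsequence $g_t$ converges pointwise to a function $g$ obeying the same bound.

For $m\in N$ and $x\in G$, the element $(m-1)x$ lies in every power of $I$. Hence $g_t(mx)-g_t(x)=\ip{(m-1)xv_t,w_t}$. In particular $g(n)-g(1)\ge c$. Put $f_m(x)=g(mx)-g(x)$. By dominated convergence,
\[
f_m(x)-Pf_m(x)=\lim_t\ip{(m-1)x\Delta v_t,w_t}=0,
\]
because $(m-1)x\in I^i$ and $D_i(\Delta v_t)\to0$. So $f_m\in\HF_j$, and by hypothesis $f_m(m')=f_m(1)$ for all $m'\in N$.

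This says that the linear extension of $g$ to $\R G$ vanishes on all products $(m-1)(m'-1)$. By \eqref{eq:perfect} it vanishes on $I_N$. This contradicts $g(n)-g(1)\ge c$.
\end{proof}

For an integer $K\ge1$, consider the mixing property
\begin{equation}\tag{$\mathrm M_K$}
\|e\mu^t\|=O(t^{-K})\qquad\text{for every }e\in\J_0 .
\end{equation}

\begin{cor}\label{cor:mix}
For every $K$ there is $k$, depending only on $K$ and $h$, such that $(\mathrm M_K)$ holds if every function in $\HF_k$ is $N$-invariant.
\end{cor}

\begin{proof}
Let $j_0=0$, $j_{r+1}=j(j_r,h)$ and $k=j_K$. Applying Proposition \ref{prop:closed} $K$ times gives $D_k(v)\le C\|\Delta^Kv\|$. By Lemmas \ref{lem:taylor} and \ref{lem:errors}, $\|ev\|\le C\|\Delta^Kv\|$. Finally $\|\Delta^K\mu^t\|\le\sup_{0\le x\le1}(1-x)^Kx^t=O(t^{-K})$.
\end{proof}

\section{From fast mixing to polynomial growth}\label{sec:avg}

We will improve an almost invariant vector by averaging it over long segments of $\ip{z_1},\dots,\ip{z_h}$ in turn. Translation by a long element could destroy the almost invariance under $N$. The first subsection constructs the operators that rule this out. An equation $X=Y+O(\eta)$ means $\|X-Y\|=O(\eta)$.

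\subsection{Averaging operators}
An \textbf{averaging family} of level $l$, accuracy $K$ and length $L$ is a sequence of symmetric probability measures $A_t$, $t\ge1$, with two properties. First, $A_t$ is supported on products of $O(t^L)$ of the elements $z_1^{\pm1},\dots,z_l^{\pm1}$. Second, for each $e\in\J_l$ and each $a\in\A$,
\[
eA_t\mu^t=O(t^{-K}),\qquad[a,A_t]\mu^t=O(t^{-K}).
\]

\begin{lem}\label{lem:commute}
Let $A=A_t$ be an averaging family of level $l<h$ and accuracy $K$. Put $z=z_{l+1}$ and $B=\mu^tA\mu^t$. Then, for each $e\in\J_l$,
\[
A\mu^{2t}-B,\quad\mu^{2t}A-B,\quad eB\quad\text{are }O(t^{1-K}),\qquad\text{and}\quad[z,B]=O(t^{2-K}).
\]
\end{lem}

\begin{proof}
Uniformly for $0\le i\le t$,
\[
\mu^iA\mu^t-A\mu^{t+i}=\sum_{r<i}\mu^{i-1-r}[\mu,A]\mu^{t+r}=O(t^{1-K}).
\]
The case $i=t$ and its adjoint give the first two bounds. It also follows that $e\mu^iA\mu^t=O(t^{1-K})$ uniformly in $i\le t$, which includes the third. Next,
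\[
[z,B]=[z,\mu^t]A\mu^t+\mu^t[z,A]\mu^t+\mu^tA[z,\mu^t].
\]
The first term equals $\sum_{i<t}\mu^{t-1-i}[z,\mu]\mu^iA\mu^t$. Since $[z,\mu]\in\J_l$, it is $O(t^{2-K})$. The second term is $O(t^{-K})$. The third is the adjoint of $-[z^{-1},\mu^t]A\mu^t$, and is bounded like the first.
\end{proof}

\begin{lem}\label{lem:family}
For $l\le h$ and $K\ge1$ there are $K_0$ and $L$, depending only on $l$ and $K$, such that $(\mathrm M_{K_0})$ implies the existence of an averaging family of level $l$, accuracy $K$ and length $L$.
\end{lem}

\begin{proof}
For $l=0$ take $A_t=1$ and $K_0=K$. To pass from $l$ to $l+1$, take a family $A=A_t$ of level $l$ and accuracy $3K+2$. With $z$ and $B$ as in Lemma \ref{lem:commute}, put
\[
m=t^K,\qquad\eta=t^{-2K},\qquad U=\frac1{2m+1}\sum_{|i|\le m}z^i,\qquad A'=AUA .
\]
By Lemma \ref{lem:commute}, uniformly for $|i|\le m$ and for each $e\in\J_l$,
\begin{equation}\label{eq:shift}
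z^iA\mu^{2t}=Bz^i+O(\eta),\qquad ez^iA\mu^{2t}=O(\eta).
\end{equation}
In particular $UA\mu^{2t}=\mu^tX+O(\eta)$, where $X=A\mu^tU$ is a contraction. Hence, for $e\in\J_l$ and $a\in\A$,
\begin{equation}\label{eq:outer}
eA'\mu^{2t}=O(\eta),\qquad[a,A]UA\mu^{2t}=O(\eta).
\end{equation}

The commutator $[a,z^i]$ is a sum of $|i|$ terms $z^{i'}[a,z^{\pm1}]z^{i''}$ with $|i''|\le m$. So \eqref{eq:ideals} and \eqref{eq:shift} give $[a,U]A\mu^{2t}=O(m\eta)$. Therefore
\[
[a,A']\mu^{2t}=\big([a,A]UA+A[a,U]A+AU[a,A]\big)\mu^{2t}=O(t^{-K}).
\]
Also $(z-1)U=O(1/m)$, so by \eqref{eq:outer}
\[
(z-1)A'\mu^{2t}=A(z-1)UA\mu^{2t}+[z,A]UA\mu^{2t}=O(t^{-K}).
\]
Since $\J_{l+1}=\J_l+\A(z-1)$, we get $eA'\mu^{2t}=O(t^{-K})$ for all $e\in\J_{l+1}$. Use $A'$ as the new family at times $2t$ and $2t+1$, and use $1$ at time $1$.
\end{proof}

\subsection{Improving an almost invariant vector}
A \textbf{test vector} is a nonnegative $v\in\ell^1(G)$ with $\|v\|=1$. Since the spectrum of $\mu$ lies in $[\frac13,1]$, Jensen's inequality gives
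\begin{equation}\label{eq:jensen}
\|\mu^{2t}v\|\ge(1-\En(v))^{2t}\ge e^{-4t\En(v)}.
\end{equation}
Also $\En(\mu^{2t}v)\le\En(v)$ and $\|\mu^{2t}v\|_1=\|v\|_1$.

\begin{lem}\label{lem:improve}
For $l\le h$ and $K\ge1$ there are $K_0$ and $E$, depending only on $l$ and $K$, such that the following holds under $(\mathrm M_{K_0})$. For every integer $t\ge1$ and every test vector $v$ with $\En(v)\le1/t$, there is a test vector $v'$ with
\[
\En(v')=O(1/t),\qquad\|v'\|_1=O(t^E)\|v\|_1,\qquad\|(g-1)v'\|=O(t^{-K})\quad\text{for each }g\in M_l .
\]
The implied constants do not depend on $t$ or $v$.
\end{lem}

\begin{proof}
For $l=0$ take $v'=\mu^{2t}v/\|\mu^{2t}v\|$ and use \eqref{eq:jensen} and $(\mathrm M_K)$.

To pass from $l$ to $l+1$, put $K_1=4K+3$. Take an averaging family $A=A_t$ of level $l$, accuracy $K_1$ and length $L$, with $z$ and $B$ as in Lemma \ref{lem:commute}. Let $v_1$ be the vector given by the present lemma at level $l$ with $K_1+L$ in place of $K$. Then $Av_1=v_1+O(t^{-K_1})$.

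Put $w=\mu^{2t}v_1$, $m=t^{2K}$ and $\eta=t^{-2K-1}$. By \eqref{eq:jensen}, $c\le\|w\|\le1$. By Lemma \ref{lem:commute}, $w=Bv_1+O(t^{1-K_1})$. By the same lemma, uniformly for $0\le i<m$ and for each $e\in\J_l$,
\begin{equation}\label{eq:translates}
z^iw=Bz^iv_1+O(\eta),\qquad ez^iw=O(\eta).
\end{equation}
Taking $e=[\Delta,z]$ gives $\En(z^{i+1}w)-\En(z^iw)=\ip{[\Delta,z]z^iw,z^{i+1}w}=O(\eta)$. Since $m\eta=1/t$, it follows that $\En(z^iw)=O(1/t)$ for all $i<m$.

Define, pointwise,
\[
u=\Big(\frac1m\sum_{i<m}(z^iw)^2\Big)^{1/2}.
\]
Then $\|u\|=\|w\|$ and $\|u\|_1\le\sqrt m\,\|v_1\|_1$. The triangle inequality in $\R^m$ gives
\[
\|(g-1)u\|^2\le\frac1m\sum_{i<m}\|(g-1)z^iw\|^2\qquad(g\in G).
\]
Hence $\En(u)=O(1/t)$, and $\|(g-1)u\|=O(\eta)$ for each $g\in M_l$ by \eqref{eq:translates}. Finally,
\[
\|(z-1)u\|^2\le\|z(u^2)-u^2\|_1\le2/m=2t^{-2K}.
\]
As $M_{l+1}=M_l\ip z$, the vector $v'=u/\|u\|$ has the required properties.
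\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Take $K_0$ and $E$ from Lemma \ref{lem:improve} with $l=h$ and $K=2$. Take $k$ from Corollary \ref{cor:mix} for this $K_0$. Then $k$ depends only on $h$, and the hypothesis of the theorem gives $(\mathrm M_{K_0})$.

The vector $v'$ of Lemma \ref{lem:improve} satisfies $\En(v')\le CD_1(v')^2=O(t^{-4})$. So there is $t_0\ge2$ such that, for $t\ge t_0$, every test vector $v$ with $\En(v)\le1/t$ yields a test vector $v'$ with
\[
\En(v')\le1/t^2,\qquad\|v'\|_1\le t^{E+1}\|v\|_1 .
\]
Since $G$ is amenable, there is a test vector $v_0$ with $\En(v_0)\le1/t_0$. Iterate, with $t_{r+1}=t_r^2$. We obtain test vectors $v_r$ such that
\[
\En(v_r)\le1/t_r,\qquad\|v_r\|_1\le(t_0\cdots t_{r-1})^{E+1}\|v_0\|_1\le Ct_r^{E+1}.
\]

We finish with the counting argument of Coulhon and Saloff-Coste \cite{CSC}. If $|g|\le c\sqrt{t_r}$ with $c$ small enough, then $\|(g-1)v_r\|\le1$, that is, $\ip{gv_r,v_r}\ge\frac12$. Therefore
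\[
\#\{g:|g|\le c\sqrt{t_r}\}\le2\sum_{g\in G}\ip{gv_r,v_r}=2\|v_r\|_1^2\le Ct_r^{2E+2}.
\]
Since $t_{r+1}=t_r^2$, this bounds the volume of every ball by a fixed polynomial in its radius.
\end{proof}

\end{document}
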